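\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\M}{\mathbf M}
\newcommand{\x}{\mathbf x}
\newcommand{\bW}{\mathbf W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fI}{\mathfrak I}
\newcommand{\nm}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1|\!|\!|}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Hypersonic flow onto a blunt body]{Hypersonic potential flow onto a blunt body:\\ the detached bow shock and the sonic surface}
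\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Blunt body problem; detached shock; hypersonic potential flow; mixed type; free boundary}
\subjclass[2020]{35M12, 35R35, 35Q31, 76H05, 76K05, 76L05}

\begin{abstract}
A blunt body in a supersonic stream carries a detached shock, behind which the gas is subsonic near the nose and supersonic further downstream. We prove that this flow exists for a prescribed body when the Mach number is large. The model is steady potential flow, with any adiabatic index $\gamma>1$ and in any dimension $n\ge2$. No symmetry of the nose is assumed. For a body asymptotic to a wedge or to a circular cone the solution is global, it is classical across a sonic surface that joins the body to the shock, and it tends to the conical flow with the weak shock at infinity. It is unique among thin shock layers, and the stand-off distance is found to leading order. For a bounded convex body of positive curvature, such as a sphere, we obtain existence and uniqueness over caps that exhaust the windward side, with no data prescribed downstream. The proof rests on one multiplier that is coercive at the stagnation point, across the sonic surface and at infinity.
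\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
When a uniform supersonic stream meets a body with a blunt nose, a shock forms at some distance ahead of it. Behind the nearly normal part of the shock the gas is subsonic. It accelerates around the nose, crosses a sonic surface and leaves as a supersonic stream. To determine this flow for a given body is the \emph{blunt body problem}, a basic problem of high speed aerodynamics \cite{CF,HP}. It is a free boundary problem for a quasilinear equation of mixed type. The solution is far from any constant state, and the free boundary meets the unknown surface on which the type changes. In this paper we solve the problem for potential flow at large Mach number.

Write $\x=(x,y)\in\R\times\R^d$ with $d=n-1\ge1$. The symbols $\nabla$, $\dv$, $\Delta$ without a subscript refer to $y$. The velocity potential $\varphi$ of a polytropic gas with adiabatic index $\gamma>1$ satisfies
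\begin{equation}\label{eq:pot}
\dv_\x(\rho\nabla_\x\varphi)=0 .
\end{equation}
The incoming flow has Mach number $\M_\infty$. We choose units in which its potential is $\varphi=x$ and Bernoulli's law for the density $\rho$ and the sound speed $c$ reads
\begin{equation}\label{eq:bern}
\rho^{\gamma-1}=\frac{2c^2}{\gamma-1}=1+\mu-|\nabla_\x\varphi|^2,\qquad \mu=\frac2{(\gamma-1)\M_\infty^2}.
\end{equation}
The incoming mass flux is then $\e=\mu^{1/(\gamma-1)}$, so $\e,\mu\to0$ as $\M_\infty\to\infty$. The local Mach number is $\M=|\nabla_\x\varphi|/c$.

The wall is a smooth graph $\mathsf W=\{x=b(y)\}$, with the body on the side $x>b(y)$ and the tip at $(1,0)$. Put
\[
\M_0^2=\frac{2|\nabla b|^2}{\gamma-1},\qquad \Gamma=\{y:\M_0(y)=1\}.
\]
We treat two classes of bodies.
\begin{description}
\item[Case A: Blunted wedge or cone, without convexity] $b\in C^\infty(\R^d)$, and

(A1) $y=0$ is the only critical point of $b$, $b(0)=1$ and $\nabla^2b(0)>0$;

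(A2) $\nabla^2b(\nabla b,\nabla b)>0$ on $\Gamma$;

(A3) there are $\delta\in(0,1)$ and $K>0$ with $K^2\ne\frac{\gamma-1}2$ such that
\[
|\partial^\alpha(b-K|y|)|\le C_\alpha|y|^{1-\delta-|\alpha|}\quad\text{for }|y|\ge1\text{ and all }\alpha .
\]
If $d=1$, $K$ may take different values on the two sides.
\item[Case B: Bounded convex body] The body is bounded and convex, with a smooth boundary of positive Gauss curvature, and $\mathsf W$ is its windward side.
\end{description}
Conditions (A1) and (A2) hold when $\nabla^2b>0$. An example in Case A is $b=(1+K^2|y|^2)^{1/2}$. Case B includes the circular cylinder, the sphere, and an ellipsoid at any incidence.

\medskip
\noindent\textbf{Problem 1 (Free boundary problem).} Find a shock $\mathsf S$ ahead of $\mathsf W$ and a solution $\varphi$ of \eqref{eq:pot}--\eqref{eq:bern} between them. It must satisfy the slip condition $\partial_\nu\varphi=0$ on $\mathsf W$, and the Rankine--Hugoniot and entropy conditions
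\begin{equation}\label{eq:RH}
\varphi=x,\qquad \rho\nabla_\x\varphi\cdot\nu_{\mathsf S}=\e\,e_x\cdot\nu_{\mathsf S}>0,\qquad\rho>\e\qquad\text{on }\mathsf S .
\end{equation}
Here $\nu_{\mathsf S}$ is the normal of $\mathsf S$ that points towards the body.

\medskip
Let $\sigma=(1+|\nabla b|^2)^{-1/2}$, and let $\nu=\sigma(-1,\nabla b)$ be the outer normal of the body. We describe the shock and the flow together by one function $H(y,z)>0$ on the slab $\Pi=\R^d\times[0,1]$, through
\begin{equation}\label{eq:profile}
\x=(b(y),y)+\eta\,\nu(y),\qquad \eta=\frac{\e zH}{\sigma},\qquad \varphi=b-\e H .
\end{equation}
The wall is $z=0$ and the shock is $z=1$, where $\varphi=x$ holds automatically. Define
\[
\nm f_j=\max_{|\alpha|+i\le j}\ \sup b^{|\alpha|}|\partial_y^\alpha\partial_z^if| .
\]
A solution of Problem 1 is called an \emph{$R$-layer} if it has the form \eqref{eq:profile} with
\begin{equation}\label{eq:class}
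H\ge b/R,\qquad \nm{H/b}_5+\nm{H_z/(\e b)}_5\le R .
\end{equation}
This says that the thickness of the layer and the normal velocity in it are of order $\e$. Our main results are the following.

\begin{thm}\label{thm:A}
Let $b$ be as in Case A and let $\ell\ge5$. There are constants $\M_1,R_1,C$, depending only on $\gamma,b,\ell$, such that for $\M_\infty>\M_1$ Problem 1 has a global solution which is an $R_1$-layer. The shock is a $C^\ell$ graph over $\R^d$, and $\varphi$ is $C^\ell$ up to the wall and the shock. Moreover:

\textup{(i)} The shock is detached. Its distance from the wall along $\nu(y)$ is
\[
\frac{\e\Psi}{\sigma\rho_0}\,(1+O(\e)),\qquad \rho_0=(\mu+\sigma^2)^{\frac1{\gamma-1}},
\]
where $\Psi>0$ is the unique smooth solution of $\dv(\Psi\nabla b)=1$. At the tip the distance is $\e(1+O(\e))/(\rho_0(0)\Delta b(0))$. The velocity differs by at most $C\e$ from the tangential part of $e_x$ on $\mathsf W$.

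\textup{(ii)} $|\M^2-\M_0^2|\le C(\e+\mu)$. If $K^2>\frac{\gamma-1}2$, the sonic set is a $C^{\ell-1}$ hypersurface, diffeomorphic to $\mathbb S^{d-1}\times[0,1]$, that joins the wall to the shock. It separates a bounded subsonic region from an unbounded supersonic region, and the gas accelerates through it. If $K^2<\frac{\gamma-1}2$, the layer is subsonic.

\textup{(iii)} Let $H^c$ describe the conical flow with the weak shock past $x=K|y|$ (Lemma \ref{lem:cone}). At equal values of $(y,z)$, the velocities and the shock normals of the two flows differ by at most $C|y|^{-\delta/2}$ for $|y|\ge1$.

\textup{(iv)} For each $R\ge R_1$ this is the only $R$-layer once $\M_\infty$ is large, depending on $R$. No behaviour at infinity beyond \eqref{eq:class} is assumed.
\end{thm}

\begin{thm}\label{thm:B}
In Case B let $s>0$ be small and let $U_s=\{y:\sigma(y)\ge s\}$. For all large $\M_\infty$, Problem 1 has a solution over the cap $U_s$, with no condition imposed over $\partial U_s$. Its shock is detached and strictly convex. It has the regularity and the property \textup{(i)} stated in Theorem \ref{thm:A}. A sonic surface joins the wall to the shock and encloses the subsonic region, and the flow is supersonic over $\partial U_s$. For each large $R$, this is the only $R$-layer over $U_s$ once $\M_\infty$ is large.
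\end{thm}

Rigorous results on detached shocks are few. Bae and Xiang \cite{BX} constructed a global detached shock at large Mach number for symmetric convex planar bodies. Their flow is subsonic everywhere behind the shock and tends to the strong shock solution at infinity. Recently Elling \cite{El} obtained, for every supersonic Mach number, infinitely many symmetric convex planar profiles that carry a bow shock of weak type. There the profile is an outcome of the construction, and the flow behind the shock is again subsonic. Flows with a sonic line have long been computed, in particular by inverse methods that start from a given shock \cite{GL}, and their qualitative properties have been studied \cite{BS}. To our knowledge, no existence theorem was known for a prescribed blunt body with a change of type behind the shock, nor for a detached shock in three dimensions.

Our starting point is the work of Hu and Qu \cite{HQ}. Following \cite{Hu18,HZ}, they consider the limit $\e=0$, in which the shock lies on the wall, and they construct nearby global solutions for sharp curved wedges with supersonic flow behind the shock. They name the blunt body as the motivating problem. Their estimates follow characteristics, and so require $\M_0>1$. For convex sharp wedges with $\M_0<1$ and $\gamma=2$, Hu \cite{Hu25} constructed approximate solutions. Attached shocks on perturbed circular cones were treated by weighted energy estimates in \cite{CXY,LWY}. Smooth accelerating transonic flows without shocks were obtained by the multiplier method of Friedrichs \cite{Fr} in the work of Kuz'min \cite{Ku} and of Weng and Xin \cite{WX}.

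The proof has three parts. First, conservation of mass in a thin layer gives a transport equation for the thickness. This is classical in thin shock layer theory \cite{HP}, and it is a differential form of the narrow estimate of \cite{HQ}. The equation has a source at the tip, so it needs no boundary data, and it yields approximate solutions of any order in $\e$. Second, the linearized shock condition is a transport operator $T$ along the same flow. We use as multiplier $T+\frac{\gamma-1}4\rho\lambda$, with a weight that decays downstream at a rate $\lambda$. The terms proportional to $\lambda$ form a sum of squares, in which the streamwise derivative has the factor $(1-\M_0^2)^2$. Thus they are positive on both sides of the sonic surface. The one missing direction on that surface is controlled by the acceleration, as in \cite{Ku}. Third, the resulting estimate loses a fixed power of $\e$ and no derivatives, so a contraction argument corrects the approximate solution. This way of using approximate solutions of high order is standard in singular perturbation theory \cite{Gu}. The change of variables \eqref{eq:profile} is a generalized hodograph transformation of the kind introduced by Chen \cite{Ch}, and we linearize with Alinhac's good unknown \cite{Al}.

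\begin{rem}
The results concern potential flow, which neglects the entropy produced by the shock. We prove nothing for the full Euler system, for moderate Mach numbers, or for the lee side of a bounded body. Some restriction such as \eqref{eq:class} is needed for uniqueness, in view of the solutions in \cite{BX}.
\end{rem}

Section \ref{s:rel} reduces the problem to the slab and linearizes it. Section \ref{s:lim} treats the limit case and builds the approximate solutions. Theorem \ref{thm:A} is proved in Section \ref{s:glob} and Theorem \ref{thm:B} in Section \ref{s:conv}.

\section{Basic differential relations}\label{s:rel}
Until Section \ref{s:conv}, $b$ is as in Case A. Then $b\ge1$, and $b$ is comparable to $1+|y|$. We regard $\e$ and $\mu$ as independent small parameters. Constants $c_1,C>0$ do not depend on them.

\subsection{Preliminary}
Let $\cS^s$ be the space of smooth functions on $\R^d$ or $\Pi$ with $\nm{b^{-s}f}_j<\infty$ for all $j$. Set $\mathrm dm=b^{-d}\dif y$. Adjoints and the inner products $(\cdot,\cdot)_\Pi$ on $\Pi$ and $(\cdot,\cdot)_1$ on $\{z=1\}$ are taken with respect to $\mathrm dm\dif z$ and $\mathrm dm$.

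Fix $R_0$ such that $|\M_0^2-1|\ge c_1$ for $|y|\ge R_0$. Take cut-offs $\chi_1\in C_c^\infty$ with $\chi_1=1$ for $|y|\le2R_0$, and $\chi_2$ with $\chi_2=0$ for $|y|\le R_0$ and $\chi_2=1$ for $|y|\ge2R_0$. Let $Z_1,Z_2,\dots$ be the fields
\[
\chi_1\partial_{y_i},\qquad \chi_2\,y\cdot\nabla,\qquad \chi_2\,(y_i\partial_{y_l}-y_l\partial_{y_i}).
\]
They are the coordinate fields near the tip and near $\Gamma$, and they are the symmetries of the cone near infinity. Each $b\partial_{y_i}$ is a combination of them with coefficients in $\cS^0$. We fix such a representation, the obvious one for $|y|\le R_0$. For $I=(i_1,\dots,i_j)$ write $Z^I=Z_{i_1}\cdots Z_{i_j}$, $|I|=j$, $W_I=Z^Iw$, and $\bW=(W_I)_{|I|=j}$.

If $X=b\beta\cdot\nabla$ with $\beta=\beta(y)\in\cS^0$, then
\begin{equation}\label{eq:c}
[Z^I,X]w=(\mathsf c\bW)_I+\text{terms of order}\le j-1 .
\end{equation}
The matrix $\mathsf c$ is the sum, over the $j$ entries of $I$, of the matrix that expresses $[Z_i,X]$ by the fields $Z$. Suppose that $\beta$ is $\nabla b$ multiplied by a positive smooth function of $\sigma$. At $y=0$ the matrix for $j=1$ is then a positive multiple of $\nabla^2b(0)$, bordered by zeros. For the cone, $X$ is a multiple of $y\cdot\nabla$ and commutes with all $Z$ near infinity. Hence
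\begin{equation}\label{eq:csign}
\mathsf c(0)\ge0,\qquad \mathsf c=O(b^{-\delta}).
\end{equation}

\subsection{Reduction to a fixed domain}
The wall is a Lipschitz graph with curvatures $O(1/b)$. So $\x=(b,y)+t\nu$ defines global coordinates $(y,t)$ for $0\le t\le c_1b(y)$. The Euclidean metric is $\mathrm dt^2+\mathfrak g_t$. Let $\mathfrak v=(\det\mathfrak g_t)^{1/2}$. At $t=0$ we have $\mathfrak g_0^{-1}=I-\sigma^2\nabla b\otimes\nabla b$ and $\mathfrak v=1/\sigma$.

Let $H$ satisfy \eqref{eq:class}, with $\e$ small, and put
\[
p=H_z/\e,\qquad J=H+\e zp,\qquad\text{so that}\quad\eta_z=\e J/\sigma>0 .
\]
The map $y\mapsto y+\eta\sigma\nabla b$ differs from the identity by a map with small derivative. Hence each surface $z=\mathrm{const}$ is a graph over $\R^d$, and \eqref{eq:profile} maps $\Pi$ diffeomorphically onto the region between the wall and the shock. The normal and tangential velocities are
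\begin{equation}\label{eq:vel}
\varphi_t=-\e\sigma p/J,\qquad V=\mathfrak g_\eta^{-1}(\nabla b-\e\nabla H-\varphi_t\nabla\eta).
\end{equation}
For the incoming flow they are $-\sigma$ and $V_\infty=\mathfrak g_\eta^{-1}(\nabla b-\eta\nabla\sigma)$.

Put $(j^t,j^y)=\mathfrak v\rho(\varphi_t,V)$. Then $\mathfrak d:=\mathfrak v\dv_\x(\rho\nabla_\x\varphi)$ equals $\partial_tj^t+\dv j^y$ in the coordinates $(y,t)$. In the coordinates $(y,z)$ the chain rule gives $\eta_z\mathfrak d=\dv(\eta_zj^y)+\partial_z(j^t-j^y\cdot\nabla\eta)$. We divide these fluxes, and the normal flux of the incoming flow, by $\e$:
\begin{equation}\label{eq:flux}
\begin{gathered}
\Phi^y=\frac{\mathfrak v\rho J}{\sigma}V,\qquad \Phi^z=-\mathfrak v\rho\Big(\frac{\sigma p}J+zV\cdot\nabla\frac H\sigma\Big),\\
\Phi_\infty=-\mathfrak v\Big(\sigma+\e V_\infty\cdot\nabla\frac H\sigma\Big)\Big|_{z=1}.
\end{gathered}
\end{equation}
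These are smooth functions of $(H,\nabla H,p,\e,\mu)$, including at $\e=0$, where
\begin{equation}\label{eq:flux0}
\begin{gathered}
V=\sigma^2\nabla b,\qquad\rho=\rho_0,\qquad\Phi_\infty=-1,\\
\Phi^y=\rho_0H\nabla b,\qquad \Phi^z=-\rho_0\Big(\frac pH+z\sigma\nabla b\cdot\nabla\frac H\sigma\Big).
\end{gathered}
\end{equation}
In particular both inequalities in \eqref{eq:RH} hold for small $\e$. So Problem 1 takes the following form.

\medskip
\noindent\textbf{Problem 2 (Problem on the slab).} Find $H$ with $H_z=0$ on $z=0$ such that
\[
\cR(H):=\dv\Phi^y+\partial_z\Phi^z=0\ \text{ in }\Pi,\qquad \cG(H):=\Phi^z|_{z=1}-\Phi_\infty=0 .
\]

\subsection{Linearized relations}
Let $D=(D_0,b\nabla)$ with $D_0=\e^{-1}\partial_z$, and let $\partial=(\partial_z,b\nabla)$. Vectors of $\R^{1+d}$ are written $\xi=(\xi_0,\xi')$. With $A=\rho(I-\nabla_\x\varphi\otimes\nabla_\x\varphi/c^2)$, define a symmetric matrix $a(y,z)$ and a vector $\beta(y)$ by
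\begin{equation}\label{eq:coef}
a(Dw,Dv)=\frac{b\mathfrak vJ}{\sigma}A(\nabla_\x w,\nabla_\x v),\qquad \beta=\frac{\mathfrak vJ}{\sigma H}(\rho V-\e V_\infty)\Big|_{z=1}.
\end{equation}
The normal part of $\nabla_\x w$ is $\sigma D_0w/J$, and its tangential part corresponds to the covector $\nabla w-(\sigma D_0w/J)\nabla\eta$. So $a$ and $\beta$ are also smooth functions of $(H,\nabla H,p,\e,\mu)$. If $H_z=0$ on $z=0$, the mixed entries $a^{0l}$, $l\ge1$, vanish there. Set
\begin{gather*}
X=b\beta\cdot\nabla,\qquad \theta=b\dv\beta,\qquad Tw=b\dv(\beta w)=Xw+\theta w,\\
Lw=-\partial_z(aDw)_0-\e b\dv(aDw)',\qquad Bw=\big((aDw)_0+Tw\big)|_{z=1},\\
\fB(w,v)=\e\big(aDw,\ b^{d-1}D(b^{1-d}v)\big)_\Pi+(Tw,v)_1 .
\end{gather*}
If $H_z=w_z=0$ on $z=0$, then $\fB(w,v)=(Lw,v)_\Pi+(Bw,v)_1$.

\begin{lem}\label{lem:lin}
The derivatives of $\cR$ and $\cG$ at $H$ in the direction $\dot H=(J/H)w$ are
\begin{equation}\label{eq:lin}
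b\dot\cR=Lw+b\,\partial_z(\cR zw/H),\qquad b\dot\cG=-Bw+b\cR w/H .
\end{equation}
\end{lem}
\begin{proof}
We have $\dot\eta=\e z\dot H/\sigma$, so $\dot\eta/\eta_z=zw/H$. At a fixed point $\x$, the variation of $\varphi$ is $-\e\dot H-\varphi_t\dot\eta=-\e w$, and that of $\rho\nabla_\x\varphi$ is $-\e A\nabla_\x w$. Since $\cR=\e^{-1}\eta_z\mathfrak d(y,\eta)$,
\[
\dot\cR=-\eta_z\mathfrak v\dv_\x(A\nabla_\x w)+\e^{-1}\partial_z(\mathfrak d\dot\eta).
\]
This is the first formula. Next, let $[j]$ be $j$ minus the flux of the incoming flow, which is divergence free. Then $\e\cG=[j^t]-[j^y]\cdot\nabla\eta$ at $t=\eta(y,1)$. The variation of $\varphi$ contributes $-\e(aDw)_0/b$. The variation of $\eta$ contributes
\[
\dot\eta\,(\partial_t[j^t]-\partial_t[j^y]\cdot\nabla\eta)-[j^y]\cdot\nabla\dot\eta=\mathfrak d\dot\eta-\dv\big([j^y](y,\eta)\,\dot\eta\big).
\]
As $[j^y]\dot\eta=\e\beta w$, the second formula follows.
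\end{proof}

\section{The limit case and approximate solutions}\label{s:lim}
Write $H=h(y)+\e\int_0^zp$, and define
\[
\cH_1=\Phi_\infty+\int_0^1\dv\Phi^y\dif z,\qquad \cH_2=\Phi^z+\int_0^z\dv\Phi^y\dif z'.
\]
Then $\cR=\partial_z\cH_2$ and $\cG=\cH_2|_{z=1}-\cH_1$. On $z=0$, $\cH_2$ is a nonzero multiple of $p$. So Problem 2 is equivalent to $\cH_1=\cH_2=0$. At $\e=0$ this system is triangular:
\begin{equation}\label{eq:tri}
\cH_1=\dv(\rho_0h\nabla b)-1,\qquad \cH_2=-\frac{\rho_0p}h+z\Big(\dv(\rho_0h\nabla b)-\rho_0\sigma\nabla b\cdot\nabla\frac h\sigma\Big).
\end{equation}

\subsection{The limit solution}
\begin{lem}\label{lem:tr}
Let $s>-d$ and $j\ge1$. If $\nm{b^{-s}f}_j<\infty$, then $\dv(u\nabla b)=f$ has a unique $C^1$ solution on $\R^d$, and $\nm{b^{-s-1}u}_j\le C\nm{b^{-s}f}_j$.
\end{lem}
\begin{proof}
Put $u=b^{s+1}w$ and $X_0=b\nabla b\cdot\nabla$. The equation becomes
\[
X_0w+\theta_sw=b^{-s}f,\qquad\theta_s=b\Delta b+(s+1)|\nabla b|^2 .
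\]
We have $\theta_s(0)>0$, and $\theta_s\to(d+s)K^2>0$ at infinity. By \eqref{eq:csign} there is a compact set not containing $0$ outside which $\theta_s+\mathsf c\ge c_1$, for all orders up to $j$. Since $X_0b=b|\nabla b|^2$, every orbit $y(t)$ of $X_0$ tends to $0$ as $t\to-\infty$ and spends a uniformly bounded time in this set. So the only possible continuous solution is
\begin{equation}\label{eq:trf}
w(y(0))=\int_{-\infty}^0\exp\Big(-\int_t^0\theta_s(y(t'))\dif t'\Big)(b^{-s}f)(y(t))\dif t ,
\end{equation}
and it is bounded. Near $0$ the backward flow is a contraction, and its derivatives of each positive order decay exponentially. Thus $w$ is $C^j$ near $0$, and then everywhere by the equation. By \eqref{eq:c}, the array $\bW$ of order $i\le j$ satisfies, along orbits,
\[
X_0\bW+(\theta_s+\mathsf c)\bW=O\big(\nm{b^{-s}f}_i+\nm w_{i-1}\big).
\]
It stays bounded as $t\to-\infty$. Gronwall's inequality and induction on $i$ give the estimate.
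\end{proof}

Taking $f=1$ gives $\Psi\in\cS^1$. By \eqref{eq:trf}, $\Psi\ge c_1b$, and the equation gives $\Psi(0)=1/\Delta b(0)$. Let $\chi_0$ vanish for $|y|\le1$ and equal $1$ for $|y|\ge2$. The lemma with $s=-\delta$ shows that $\Psi-\chi_0|y|/(dK)\in\cS^{1-\delta}$. The \emph{limit solution} of \eqref{eq:tri} is
\[
h_0=\frac\Psi{\rho_0},\qquad p_0=zh_0\Big(\frac1{\rho_0}-\sigma\nabla b\cdot\nabla\frac{h_0}\sigma\Big).
\]

Let $\bar a,\bar\beta,\bar\rho$ be the values of $a,\beta,\rho$ on the limit solution at $\e=\mu=0$. Put $e=\nabla b/|\nabla b|$ and $\xi'=\xi_\parallel e+\xi_\perp$. Since $c^2=\frac{\gamma-1}2\sigma^2$ and $\M=\M_0$ in this limit, \eqref{eq:coef} gives
\begin{equation}\label{eq:model}
\bar a(\xi,\xi)=\alpha_1\xi_0^2+\alpha_2|\xi_\perp|^2+\alpha_2\sigma^2(1-\M_0^2)\xi_\parallel^2,\qquad\bar\beta=\bar\rho\nabla b .
\end{equation}
Here $\bar\rho=\sigma^{2/(\gamma-1)}$, $\alpha_1=b\bar\rho^2/\Psi$ and $\alpha_2=\Psi/(b\sigma^2)$. These three functions lie in $\cS^0$ and are bounded below by a positive constant. The form $\bar a$ is smooth and positive definite at $y=0$.

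\subsection{Conical flow and approximate solutions}
\begin{lem}\label{lem:cone}
For $b=K|y|$ and small $\e,\mu$, Problem 2 has a solution $H^c$ on $y\neq0$ with $(h,p)=|y|(\hat h,\hat p(z))$. It is smooth in $(z,\e,\mu)$, and at $\e=0$ it is the limit solution of the cone.
\end{lem}
\begin{proof}
For such $(h,p)$, $\Phi^z$ does not depend on $y$, and $\Phi^y$ is $y$ times a function of $z$. So $(\cH_1,\cH_2)$ is a smooth map of $(\hat h,\hat p)\in\R\times C[0,1]$ into the same space. At $\e=0$ its derivative is triangular and invertible, by \eqref{eq:tri}. Apply the implicit function theorem. Solving $\cH_2=0$ for $\hat p$ gives a smooth system of ordinary differential equations in $z$, which yields the smoothness.
\end{proof}
The shock of this flow approaches the cone as $\e\to0$, so it belongs to the weak branch. For $d=1$ it is the usual weak oblique shock on each side.

\begin{prop}\label{prop:app}
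For every $N$ there is $H^a=h+\e\int_0^zp$, with $p=0$ on $z=0$, such that
\begin{align*}
(h-h_0,\ p-p_0)&=O(\e)&&\text{in }\cS^1,\\
(h,p)-\chi_0|y|(\hat h,\hat p)&=O(1)&&\text{in }\cS^{1-\delta},\\
(\cR(H^a),\ \cG(H^a))&=O(\e^N)&&\text{in }\cS^{-\delta}.
\end{align*}
\end{prop}
\begin{proof}
Start from $(h_0,p_0)+\chi_0|y|\big((\hat h,\hat p)-(\hat h,\hat p)|_{\e=0}\big)$. It has the first two properties. For large $|y|$, this pair and $b$ differ by elements of $\cS^{1-\delta}$ from an exact conical solution. So $(\cH_1,\cH_2)$ is a smooth function of $\e$ with values in $\cS^{-\delta}$. It vanishes at $\e=0$.

Suppose that $(\cH_1,\cH_2)=\e^if+O(\e^{i+1})$ with $i\ge1$. By Lemma \ref{lem:tr}, the derivative of \eqref{eq:tri} at $(h_0,p_0)$ is an isomorphism from $\cS^{1-\delta}\times\cS^{1-\delta}$ to $\cS^{-\delta}\times\cS^{-\delta}$. Subtract $\e^i$ times the preimage of $f$. The residual becomes $O(\e^{i+1})$. The condition $p=0$ on $z=0$ is preserved, because the second component of $f$ vanishes there. Repeat until $i=N$.
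\end{proof}

\section{Global detached shock for a body without convexity}\label{s:glob}
Fix $\kappa>0$. Let $\|w\|_j$ be the sum of the $L^2(\mathrm dm\dif z)$ norms of $b^{-\kappa}Z^I\partial_z^iw$ with $|I|+i\le j$, and let $H^j_\kappa$ be the corresponding space. Let $|w|_j$ be the analogous norm on $z=1$. The metric $b^{-2}\mathrm dy^2$ has bounded geometry, and the weight is comparable to a constant on its unit balls. So the usual Sobolev, trace, product and interior elliptic estimates hold in these spaces. Define
\[
\cE_j(w)^2=\sum_{|I|\le j}\Big(\e\|DW_I\|_0^2+|TW_I|_0^2+|W_I|_0^2\Big),\qquad\cE_{-1}=0 .
\]
For each $y$,
\begin{equation}\label{eq:poin}
\int_0^1W^2\dif z\le2W(y,1)^2+2\e^2\int_0^1|DW|^2\dif z .
\end{equation}
Hence $\|W_I\|_0\le C\cE_j$ and $\|W_I\|_1\le C\e^{-1/2}\cE_j$ for $|I|\le j$.

\subsection{The multiplier and the main a priori estimate}
Let $\lambda(s)$ be smooth and nonincreasing, equal to $\Lambda$ for $s\le s_0$ and to $2\kappa$ for $s\ge2s_0$. We write $\lambda$ for $\lambda(b(y))$, and set
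\[
F=\exp\Big(-\int_1^b\lambda(s)\frac{\mathrm ds}s\Big),\qquad G=\frac{\gamma-1}4\bar\rho\lambda,\qquad Y=F(T+G)F^{-1}.
\]
The weight $F$ is comparable to $b^{-2\kappa}$. The operator $Y$ acts only in $y$, and it equals $X$ plus a function.

\begin{prop}\label{prop:main}
Let $k\ge0$. There are $s_0,\Lambda,\delta_0,c_1,C$ with the following property. Suppose that $a$ is symmetric and $\e+\nm{a-\bar a}_{2k+2}+\nm{\beta-\bar\beta}_{2k+2}\le\delta_0$. Then for $w\in C_c^\infty(\Pi)$ and $0\le j\le k$,
\begin{equation}\label{eq:main}
\sum_{|I|=j}\fB\big(w,Y(Z^I)^*FZ^Iw\big)\ge c_1\cE_j(w)^2-C\cE_{j-1}(w)^2 .
\end{equation}
Moreover, for functions $u(y)$ in $H^1_\kappa$,
\begin{equation}\label{eq:Y}
\int u\,Y(Fu)\dif m\ge c_1\int Fu^2\dif m .
\end{equation}
\end{prop}
No boundary condition is imposed on $w$ here.

\begin{proof}
A term is called \emph{negligible} if it is bounded by $C_\lambda(\cE_{j-1}\cE_j+\e^{1/2}\cE_j^2)$, where $C_\lambda$ may depend on the function $\lambda$.

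\emph{Step 1: the basic identity.} Let $\omega=b^{1-d}F$. For a vector field $Z$ in $y$, define the matrix $\mathsf C_Z$ by $DZ=ZD+\mathsf C_ZD$. Then
\[
D\big(\omega(T+G)W\big)=\omega\big(X+\mathsf C_X+\theta+G\big)DW+(XW)D\omega+WD(\omega(\theta+G)).
\]
Use $XW=\beta\cdot(DW)'$ and $2a(DW,XDW)=X(a(DW,DW))-(Xa)(DW,DW)$. Integrating by parts in $y$, in the interior and on $z=1$, we get
\begin{equation}\label{eq:id}
\begin{split}
\fB(W,Y(FW))={}&\e\iint F\big(\cP(DW)+O(C_\lambda|DW||W|)\big)\dif m\dif z\\
&+\int_{z=1}F\big((TW)^2+\varpi W^2\big)\dif m ,
\end{split}
\end{equation}
where $\varpi=\frac12G(\theta-X\log(\omega G))$ and
\begin{multline*}
\cP(\xi)=-\tfrac12(Xa)(\xi,\xi)+a(\xi,\mathsf C_X\xi)+(\tfrac12\theta+G)a(\xi,\xi)\\
+a(\xi,D\log\omega)\,\beta\cdot\xi'-\tfrac12(X\log\omega)\,a(\xi,\xi).
\end{multline*}
For $W=W_I$ the $O$-term is negligible. Now $D\log\omega=-(d-1+\lambda)(0,\nabla b)$. So for $(a,\beta)=(\bar a,\bar\beta)$ we have $\cP=\cP_0+\lambda\cP_1$, with $\cP_0$ independent of $\lambda$ and
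\[
\cP_1(\xi)=\bar\rho\Big(\Big(\frac{|\nabla b|^2}2+\frac{\gamma-1}4\Big)\bar a(\xi,\xi)-\bar a(\xi,(0,\nabla b))\,\nabla b\cdot\xi'\Big).
\]
Inserting \eqref{eq:model} and $|\nabla b|^2=\frac{\gamma-1}2\M_0^2$, we find the sum of squares
\begin{equation}\label{eq:sos}
\cP_1(\xi)=\frac{\gamma-1}4\bar\rho\Big((1+\M_0^2)\big(\alpha_1\xi_0^2+\alpha_2|\xi_\perp|^2\big)+\alpha_2\sigma^2(1-\M_0^2)^2\xi_\parallel^2\Big).
\end{equation}
For the same coefficients, $\theta-X\log\bar\rho=\bar\rho b\Delta b$ and $X\lambda\le0$. Hence
\begin{equation}\label{eq:varpi}
\varpi\ge\tfrac12G\bar\rho\big(b\Delta b+(d-1+\lambda)|\nabla b|^2\big).
\end{equation}

\emph{Step 2: commutators in the interior.} The interior part of $\fB(w,Yv)$ has the form
\[
\fI(w,v)=\e(Dw,\ \mathcal ADv+A'v)_\Pi ,
\]
where $A'$ is a vector function and $\mathcal A$ is a matrix operator of first order in the fields $Z$, with principal part $aX$. For any form of this type, $\fI_Z(w,v):=\fI(w,Z^*v)-\fI(Zw,v)$ is again of this type. Its operator is $[Z,\mathcal A]-\mathcal A\mathsf C_Z-\mathsf C_Z^{\mathsf T}\mathcal A$, up to terms of order zero. In our case the principal part is
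\[
a_ZX+a[Z,X],\qquad a_Z=Za-a\mathsf C_Z-\mathsf C_Z^{\mathsf T}a ,
\]
which does not depend on $\lambda$. Let $I_l$ be $I$ with its $l$-th entry deleted. By iteration,
\[
\fI(w,(Z^I)^*v)=\fI(W_I,v)+\sum_{l=1}^j\fI_{Z_{i_l}}(W_{I_l},v)+\cdots,
\]
where the omitted terms are forms of the same type applied to $(W_{I'},v)$ with $|I'|\le j-2$. Take $v=FW_I$, and move the first order operators to the first factor. The omitted terms are then negligible. Summed over $I$, the middle terms equal $\e\iint F\,\mathcal C(D\bW)\dif m\dif z$ up to negligible terms, where
\[
\mathcal C(D\bW)=-\sum_{|I|=j}\sum_{l=1}^j\Big(a_{Z_{i_l}}(DXW_{I_l},DW_I)+a(D[Z_{i_l},X]W_{I_l},DW_I)\Big).
\]
In this formula $X$ and $[Z,X]$ are written as combinations of the fields $Z$, and their coefficients are taken outside $D$. Thus $\mathcal C$ is a quadratic form in $D\bW$ with bounded coefficients independent of $\lambda$.

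\emph{Step 3: commutators on the shock.} We have
\[
\big(Tw,Y(Z^I)^*FW_I\big)_1=\big(Z^ITw,F(T+G)W_I\big)_1+\big([Z^I,Y^*]Tw,FW_I\big)_1 .
\]
By \eqref{eq:c}, $(Z^ITw)_{|I|=j}=T\bW+\mathsf c\bW$ up to terms of lower order. Also $Y^*$ is $-X$ plus a function, so $[Z^I,Y^*]$ has the principal part $-\sum_{I'}\mathsf c_{II'}Z^{I'}$. The lower order terms are negligible. Sum over $I$, and integrate $G\bW\cdot T\bW$ by parts as in Step 1. Up to negligible terms, the boundary part of \eqref{eq:main} is at least
\begin{equation}\label{eq:bd}
\int_{z=1}F\Big(\tfrac12|T\bW|^2+(\varpi-C|\mathsf c|^2)|\bW|^2+G\,\mathsf c\bW\cdot\bW\Big)\dif m ,
\end{equation}
with $C$ independent of $\lambda$.

\emph{Step 4: choice of $\lambda$.} Take $(a,\beta)=(\bar a,\bar\beta)$. We choose $\lambda$ so that, for $j\le k$,
\begin{equation}\label{eq:pos}
\begin{gathered}
\sum_{|I|=j}(\cP_0+\lambda\cP_1)(DW_I)+\mathcal C(D\bW)\ge c_1|D\bW|^2,\\
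\varpi-C|\mathsf c|^2+G\mathsf c\ge c_1,\qquad G+\tfrac12(\theta-X\log\omega)\ge c_1 .
\end{gathered}
\end{equation}

\underline{Near infinity.} For the cone $b=K|y|$ and large $|y|$, $X=\bar\rho K^2y\cdot\nabla$, and the form $\bar a(Dw,Dv)$ is invariant under dilations and rotations. So $X\bar a$, $\mathsf C_X$, $\bar a_Z$, $[Z,X]$, $\mathsf c$ and $\mathcal C$ all vanish. Also $\theta=(d-1)\bar\rho K^2$, and
\[
\cP_0(\xi)=(d-1)\bar\rho K^2\big(\alpha_1\xi_0^2+\alpha_2|\xi_\perp|^2\big)\ge0 .
\]
For our $b$ these relations hold up to $O(b^{-\delta})$. By \eqref{eq:sos}, $\cP_1$ is uniformly positive definite for $|y|\ge R_0$. Together with \eqref{eq:varpi}, this gives $s_0$ such that \eqref{eq:pos} holds on $\{b\ge s_0\}$ for every nonincreasing $\lambda\ge2\kappa$. It remains to treat the compact set $\{b\le s_0\}$, where $\lambda=\Lambda$.

\underline{The boundary terms.} Near $y=0$ we have $\Delta b\ge c_1$, and $\mathsf c(0)\ge0$. Away from $y=0$ we have $|\nabla b|\ge c_1$. So the last two inequalities of \eqref{eq:pos} hold for large $\Lambda$.

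\underline{The interior terms.} The form $\sum_I\cP_1(DW_I)$ is nonnegative, and it is definite off $\Gamma$. For $|y|\le R_0$, $D\bW$ lies in the fixed linear space of arrays $(D_0\partial_y^Iw,\ b\partial_{y_l}\partial_y^Iw)$, whose second part is symmetric in $(l,I)$. On $\Gamma$, by \eqref{eq:sos} and this symmetry, the form vanishes only if
\[
DW_I=\tau\,e_{i_1}\cdots e_{i_j}\,\hat e,\qquad \hat e=(0,e),\quad\tau\in\R .
\]
On $\Gamma$ we have $\bar a\hat e=0$. So on such an array only the terms containing a derivative of $\bar a$ survive in $\cP_0$ and $\mathcal C$. Since $X=b|\beta|\,e\cdot\nabla$, they give
\[
\sum_I\cP_0(DW_I)+\mathcal C(D\bW)=-(j+\tfrac12)\tau^2(X\bar a)(\hat e,\hat e).
\]
Using $\bar a\hat e=0$ again, and \eqref{eq:model},
\[
-(X\bar a)(\hat e,\hat e)=-X\big(\bar a(\hat e,\hat e)\big)=\alpha_2\sigma^2X\M_0^2=\frac{4\alpha_2\sigma^2b\bar\rho}{\gamma-1}\,\nabla^2b(\nabla b,\nabla b).
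\]
This is positive by (A2). Thus the part independent of $\Lambda$ is positive wherever the coefficient of $\Lambda$ vanishes. By compactness, the first inequality of \eqref{eq:pos} holds for large $\Lambda$.

\emph{Step 5: conclusion.} With $\lambda$ fixed, the inequalities \eqref{eq:pos} persist for $(a,\beta)$ near $(\bar a,\bar\beta)$, with $\cP$ in place of $\cP_0+\lambda\cP_1$. Steps 1--3 then give \eqref{eq:main} for small $\delta_0$. Finally, integration by parts shows that the left side of \eqref{eq:Y} equals $\int F(G+\frac12(\theta-X\log\omega))u^2\dif m$.
\end{proof}

\subsection{The linear problem}
In this subsection and the next, $\kappa=1-\delta/2$ and $k=\ell+n$. The coefficients $a,\beta$ are those of $H^a$, so they are $O(\e+\mu)$-close to $\bar a,\bar\beta$ in $\cS^0$. We take $F,G$ from Proposition \ref{prop:main} at order $k+1$. The exponents $N_1,N_2,\dots$ depend on $k$ but not on $N$. Constants that depend on $N$ are absorbed by a factor $\e^{-1}$.

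For functions $r=(r_i,r_{il})$ on $\Pi$ with $r_{il}=r_{li}$, and $r_i=0$ on $z=0$, put
\[
Pw=-2\sum r_iZ_i\partial_zw-\sum r_{il}Z_iZ_lw,\qquad P'w=\sum r_iZ_iw\big|_{z=1}.
\]
Let $[r]$ be $\|r\|_k+|r|_k$ computed without the weight $b^{-\kappa}$. Then $\nm r_1\le C[r]$. Let $\tn w_j=\|w\|_{j+1}+|\partial w|_j$. We consider
\begin{equation}\label{eq:LP}
(L+P)w=f\ \text{ in }\Pi,\qquad (B+P')w=g\ \text{ on }z=1,\qquad w_z=0\ \text{ on }z=0 .
\end{equation}

\begin{prop}\label{prop:lin}
There is $N_1$ such that the following holds if $\e,\mu$ are small and $[r]<\e^{N_1}$. For $f,g\in H^k_\kappa$, problem \eqref{eq:LP} has a unique solution with $\tn w_k<\infty$, and
\begin{equation}\label{eq:est}
\tn w_j\le\e^{-N_1}(\|f\|_j+|g|_j)\qquad\text{for }j=0\text{ and }j=k .
\end{equation}
\end{prop}
\begin{proof}
\emph{Step 1: the perturbation.} Let $\fP(w,v)=(Pw,v)_\Pi+(P'w,v)_1$. After integration by parts no boundary term remains, and
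\begin{multline*}
\fP(w,v)=\iint\Big(\sum r_i(Z_iw\,v_z+w_zZ_iv)+\sum r_{il}Z_iwZ_lv\\
+O(\nm r_1)|\partial w||v|\Big)\dif m\dif z .
\end{multline*}
The principal part is symmetric, so one more integration by parts along $X$ gives $|\fP(W,FTW)|\le C\nm r_1\|W\|_1^2$. For $|I|=j$ the commutator $[Y,(Z^I)^*]$ has order at most $j$. Hence, with coefficients $c_{II'}\in\cS^0$,
\[
Y(Z^I)^*FW_I=(Z^I)^*(FTW_I)+\sum_{|I'|\le j}(Z^{I'})^*(c_{II'}FW_I).
\]
Moving the adjoints to the other side, we obtain for $w\in C_c^\infty(\Pi)$
\begin{align}
|(f,Y(Z^I)^*FW_I)_\Pi|+|(g,Y(Z^I)^*FW_I)_1|&\le C\e^{-1/2}(\|f\|_j+|g|_j)\cE_j,\label{eq:data}\\
|\fP(w,Y(Z^I)^*FW_I)|&\le C\e^{-1}\nm r_1\cE_j^2+C\e^{-1/2}\mathcal K_j\cE_j .\label{eq:pert}
\end{align}
Here $\mathcal K_j=\sum_{|I'|\le j}(\|[Z^{I'},P]w\|_0+|[Z^{I'},P']w|_0)$, so $\mathcal K_0=0$. The product and trace estimates give
\begin{equation}\label{eq:K1}
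\mathcal K_j\le C[r]\,\|w\|_{k+1}\qquad(j\le k).
\end{equation}
The operator $P$ contains at most one $z$-derivative. So for $r\in C_c^\infty(\Pi)$ we also have
\begin{equation}\label{eq:K2}
\mathcal K_j\le C\e^{-1/2}\nm r_1\cE_j+C_{r,\e}\,\cE_{j-1}\qquad(j\le k+1).
\end{equation}

\emph{Step 2: the estimate.} We prove \eqref{eq:est} for solutions $w\in H^{j+2}_\kappa$. Both sides are continuous in this space. So we may assume $w\in C_c^\infty(\Pi)$. Indeed, cut off and mollify in $y$, approximate in $z$, and subtract $zw_z(y,0)$.

Add the inequalities \eqref{eq:main} with rapidly decreasing weights, and use \eqref{eq:data}--\eqref{eq:K1}. If $N_1\ge3$, this gives
\[
\cE_0\le C\e^{-1/2}(\|f\|_0+|g|_0),\qquad \cE_k\le C\e^{-1/2}\big(\|f\|_k+|g|_k+[r]\|w\|_{k+1}\big).
\]
The coefficient of $w_{zz}$ in $L$ is $-a^{00}/\e$, and $a^{00}\ge c_1$. By induction on the number of $z$-derivatives,
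\[
\|w\|_{k+1}\le\e^{-N_2}(\cE_k+\|Lw\|_{k-1})\le\e^{-N_2}\big(\cE_k+\|f\|_{k-1}+C[r]\|w\|_{k+1}\big).
\]
For $N_1\ge N_2+2$ the terms containing $[r]$ are absorbed. Thus $\cE_j+\|w\|_{j+1}\le\mathcal Q$ for $j=0$ and $j=k$. Here and below, $\mathcal Q$ denotes $\|f\|_j+|g|_j$ multiplied by a power of $\e^{-1}$ that does not depend on $N_1$ or $N$.

It remains to bound $|\partial w|_j$. Let $W=W_I$ with $|I|\le j$. The principal parts of $L+P$ and $B+P'$ are those of $L$ and $B$ with $a$ replaced by a symmetric matrix $\hat a=a+O(|r|/\e)$. Commuting $Z^I$ with \eqref{eq:LP} and using the trace theorem, we get
\[
\|(L+P)W\|_0+|(\hat aDW)_0+TW|_0\le\mathcal Q .
\]
Multiply $(L+P)W$ by $zb^{-2\kappa}W_z$ and integrate by parts. This gives the Rellich inequality
\[
\Big|\int_{z=1}\Big(\tfrac12\hat a(DW,DW)-(\hat aDW)_0D_0W\Big)b^{-2\kappa}\dif m\Big|\le\mathcal Q^2 .
\]
The norms $|TW|_0$ and $|W|_0$ are bounded by $\cE_j$. So $|XW|_0+|(\hat aDW)_0|_0\le\mathcal Q$. By \eqref{eq:model}, $\hat a(\xi,\xi)+C(\beta\cdot\xi')^2\ge c_1|\xi|^2$. Therefore $|DW|_0\le\mathcal Q$, and \eqref{eq:est} follows for large $N_1$.

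\emph{Step 3: existence for smooth data.} Let $r,f,g$ be smooth with compact support. By \eqref{eq:main}, \eqref{eq:pert} and \eqref{eq:K2}, there are weights $t_j>0$, depending on $r$ and $\e$, such that
\[
E=\sum_{j\le k+1}t_j\sum_{|I|=j}(Z^I)^*FZ^I\quad\text{satisfies}\quad(\fB+\fP)(v,YEv)\ge\cE_{k+1}(v)^2
\]
for all $v\in C_c^\infty(\Pi)$. We use Lions' lemma \cite[Chapter III]{Li}, which states the following. Let $\mathcal D$ be a subspace of a Hilbert space $\mathcal Y$. Let $\mathfrak b$ be a bilinear form on $\mathcal Y\times\mathcal D$, continuous in its first argument, with $\mathfrak b(v,v)\ge\|v\|_{\mathcal Y}^2$ on $\mathcal D$. Then every functional on $\mathcal D$ that is bounded in the norm of $\mathcal Y$ equals $\mathfrak b(w,\cdot)$ for some $w\in\mathcal Y$.

Take $\mathcal D=C_c^\infty(\Pi)$, and let $\mathcal Y$ be its completion in the norm $\cE_{k+1}$. In view of \eqref{eq:data}, we obtain $w$ with $\cE_{k+1}(w)<\infty$ such that the functional
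\[
\mathfrak r(v)=(\fB+\fP)(w,v)-(f,v)_\Pi-(g,v)_1
\]
vanishes on $YE\mathcal D$.

We claim that $\mathfrak r=0$. Fix $\chi\in C^\infty[0,1]$. Then $\mathfrak r(\chi(z)v(y))=\int uv\dif m$ for some $u\in H^k_\kappa(\R^d)$. Since $Y$ and $E$ act only in $y$, we have $EY^*u=0$. The operator $F^{-1}E$ is uniformly elliptic for the metric $b^{-2}\mathrm dy^2$, with coefficients in $\cS^0$. So $Y^*u$ lies in every $H^i_\kappa$. Pairing the equation with $Y^*u$ gives $Y^*u=0$. Then \eqref{eq:Y} gives $u=0$, which proves the claim.

Thus $w$ is a weak solution. Solving the equation for $w_{zz}$ repeatedly shows that $w\in H^{k+2}_\kappa$. The natural boundary conditions of $\fB+\fP$ are those in \eqref{eq:LP}, because $a^{0l}=r_i=0$ on $z=0$.

\emph{Step 4: general data.} Approximate $r,f,g$ in their norms by smooth compactly supported data, keeping $r_i=0$ on $z=0$. This is done by cutting off and mollifying in $y$, and then approximating in $z$. Step 2 applies to the solutions from Step 3, and a weak limit of them solves \eqref{eq:LP} and satisfies \eqref{eq:est}. Uniqueness follows from the case $j=0$ of Step 2.
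\end{proof}

\subsection{Existence of the global solution}
We look for $H=H^a+(J^a/H^a)w$, where $J^a=H^a+zH^a_z$. The wall condition is equivalent to $w_z=0$ on $z=0$. Let $\mathbf w=(w,\partial w)/b$. For $|\mathbf w|\le\e^2$,
\[
b\cR(H)=-\sum q^{il}(y,z,\mathbf w)\,\partial_i\partial_lw+b\,q(y,z,\mathbf w),\qquad q^{il}=q^{li},
\]
where $\partial_0,\dots,\partial_d$ are the components of $\partial$. Negative powers of $\e$ enter only through $p=H_z/\e$. So the derivatives of $q^{il}$ and $q$ of any fixed order, with respect to $Z$, $z$ and $\mathbf w$, are bounded by a fixed power of $\e^{-1}$. The same holds for $\cG$.

By \eqref{eq:flux0}, $\e q^{00}$ is close to $\alpha_1$. Also $q^{0l}=0$ for $l\ge1$ at points where $z=0$ and $w_z=0$. Indeed, on $z=0$ the flux $\Phi^z$ is a multiple of $p$, and $\Phi^y$ is even in $p$.

Put $\Theta=q^{00}(y,z,0)/q^{00}(y,z,\mathbf w)$. By Lemma \ref{lem:lin}, the principal part of $L$ is $-\sum q^{il}(y,z,0)\partial_i\partial_l$. So the second order part of $\Theta b\cR(H)-Lw$ contains no $w_{zz}$, and it can be written as $P[w]w$. Here $P[w]$ is an operator of the type considered above, whose coefficients $r[w]$ are smooth functions of $(y,z,\mathbf w)$ that vanish at $\mathbf w=0$. If $w_z=0$ on $z=0$, then $r_i[w]=0$ there. Define
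\[
f[w]=(L+P[w])w-\Theta b\cR(H),\qquad g[w]=(B+P'[w])w+b\cG(H).
\]
Problem 2 is then \eqref{eq:LP} with the data $r[w],f[w],g[w]$.

Both $f[w]/b$ and $g[w]/b$ are smooth functions of $(y,z,\mathbf w)$. At $\mathbf w=0$ they equal $-\cR(H^a)$ and $\cG(H^a)$. By \eqref{eq:lin}, their first derivatives in $\mathbf w$ at $\mathbf w=0$ are linear in $\cR(H^a)$ and $\partial_z\cR(H^a)$. Since $1-\delta<\kappa<1$, the function $b^{1-\delta-\kappa}$ is in $L^2(\mathrm dm)$, and $[\mathbf w]\le C\tn w_k$.

Let $\mathcal B$ be the set of $w$ with $w_z=0$ on $z=0$ and $\tn w_k\le\e^{N/2}$. Taylor's formula and the product estimates give $N_3$ such that, for $w,\tilde w,u\in\mathcal B$,
\begin{gather*}
[r[w]]\le\e^{N/2-N_3},\qquad\|f[w]\|_k+|g[w]|_k\le\e^{N-N_3},\\
\|f[w]-f[\tilde w]\|_0+|g[w]-g[\tilde w]|_0\le\e^{N/2-N_3}\tn{w-\tilde w}_0,\\
\|(P[w]-P[\tilde w])u\|_0+|(P'[w]-P'[\tilde w])u|_0\le\e^{N/2-N_3}\tn{w-\tilde w}_0 .
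\end{gather*}
Fix $N\ge2(N_1+N_3)+4$, and let $\e,\mu$ be small. By Proposition \ref{prop:lin}, the map that sends $w$ to the solution of \eqref{eq:LP} with data $r[w],f[w],g[w]$ maps $\mathcal B$ into itself. It is a contraction for $\tn\cdot_0$. By weak compactness, $\mathcal B$ is complete in this norm. The fixed point solves Problem 2. By Sobolev's inequality,
\begin{equation}\label{eq:err}
\nm{b^{-\kappa}(H-H^a)}_{\ell+1}\le C\e^{N/2}.
\end{equation}
With Proposition \ref{prop:app}, this gives
\begin{equation}\label{eq:close}
\nm{(H-h_0)/b}_\ell+\nm{(p-p_0)/b}_\ell\le C\e .
\end{equation}
Now take $\e=\mu^{1/(\gamma-1)}$. We have obtained a global $R_1$-layer of class $C^\ell$ for all large $\M_\infty$.

\subsection{Structure of the flow and asymptotic behaviour}
Part (i) of Theorem \ref{thm:A} follows from \eqref{eq:profile}, \eqref{eq:vel} and \eqref{eq:close}. These formulas also give $\nm{\M^2-\M_0^2}_{\ell-1}\le C(\e+\mu)$.

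By (A2), $\Gamma$ is a compact regular level set of $\M_0^2$, and $\M_0$ increases whenever an orbit of $\nabla b$ meets it. Every nonconstant orbit runs from the tip, where $\M_0=0$, to infinity. So it meets $\Gamma$ exactly once if $K^2>\frac{\gamma-1}2$, and never if $K^2<\frac{\gamma-1}2$. In the first case the flow identifies $\Gamma$ with a small sphere around $0$. The implicit function theorem shows that $\{\M=1\}$ is a $C^{\ell-1}$ graph over $\Gamma\times[0,1]$.

In the coordinates $(y,z)$, the derivative along the velocity is
\[
V\cdot\nabla+\frac{\sigma\Phi^z}{\mathfrak v\rho J}\,\partial_z .
\]
Applied to $\M^2$, it gives $\sigma^2\nabla b\cdot\nabla\M_0^2+O(\e+\mu)$, which is positive near $\Gamma$. This proves (ii).

By \eqref{eq:err} and Proposition \ref{prop:app}, the quantities $H/|y|$, $\nabla H$ and $p/|y|$ differ from their conical values by $O(|y|^{-\delta/2})$. Together with (A3) and \eqref{eq:vel}, this proves (iii).

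\subsection{Uniqueness}\label{ss:uniq}
Let $H$ be any $R$-layer. Constants may now depend on $R$. By \eqref{eq:class}, $\cH_1$ and $\cH_2$ differ from the expressions \eqref{eq:tri} by $O(\e)$ in $\nm\cdot_3$. Lemma \ref{lem:tr} and the second equation therefore give
\begin{equation}\label{eq:rigid}
\nm{(h-h_0)/b}_3+\nm{(p-p_0)/b}_2\le C\e .
\end{equation}

Let $\tilde H$ be a second $R$-layer, and put $H_\tau=H+\tau(\tilde H-H)$ for $0\le\tau\le1$. Each $H_\tau$ satisfies \eqref{eq:class} and \eqref{eq:rigid}. So $\nm{\cR(H_\tau)}_1\le C\e$, and the coefficients $a_\tau,\beta_\tau$ are $O(\e+\mu)$-close to $\bar a,\bar\beta$ in $\nm\cdot_2$. Define
\[
w=\frac HJ(\tilde H-H),\qquad\vartheta_\tau=\frac{1+\e zp/H}{1+\e zp_\tau/H_\tau}.
\]
Then $\tilde H-H=(J_\tau/H_\tau)\vartheta_\tau w$. By \eqref{eq:rigid}, $\nm{\vartheta_\tau-1}_2\le C\e^2$, and hence $\nm{D\vartheta_\tau}_1\le C\e$. Apply \eqref{eq:lin} at $H_\tau$, test with $v$, and integrate over $\tau$. Since both $H$ and $\tilde H$ are solutions,
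\begin{equation}\label{eq:diff}
\fB(w,v)+\e\big(w\varrho,\ b^{d-1}D(b^{1-d}v)\big)_\Pi=0 .
\end{equation}
Here $\fB$ has the coefficients $a=\int_0^1\vartheta_\tau a_\tau\dif\tau$ and $\beta=\int_0^1\vartheta_\tau|_{z=1}\beta_\tau\dif\tau$, and
\[
\varrho=\int_0^1\Big(a_\tau D\vartheta_\tau-\frac{bz\vartheta_\tau\cR(H_\tau)}{H_\tau}(1,0)\Big)\dif\tau,\qquad\nm\varrho_1\le C\e .
\]
Use Proposition \ref{prop:main} with $k=0$ and $\kappa=2$, and take $v=Y(Fw)$. Since $\nm{w/b}_2<\infty$, all integrals converge and \eqref{eq:id} is valid. The first term of \eqref{eq:diff} is at least $c_1\cE_0^2$. In the second term, integrate by parts along $X$ in the part containing $XDw$. By \eqref{eq:poin}, that term is then at most $C\e\cE_0^2$. Hence $w=0$ for small $\e$. The proof of Theorem \ref{thm:A} is complete.\qed

\section{Bounded convex bodies}\label{s:conv}
We now prove Theorem \ref{thm:B}. The function $b$ is defined on an open convex set $O$. It satisfies $\nabla^2b>0$, and $\nabla b$ maps $O$ onto $\R^d$. Each $U_s$ is compact. Since
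\[
\nabla b\cdot\nabla\sigma=-\sigma^3\nabla^2b(\nabla b,\nabla b)<0\quad\text{for }y\ne0,
\]
$U_s$ is invariant under the backward flow of $\nabla b$.

Let $V_0$ be the tangential part of $e_x$ on the wall, and let $\mathrm{II}\ge c_1$ be the second fundamental form. The function $\sigma=-\nu\cdot e_x$ is smooth on the whole closed surface, and $V_0\sigma=-\mathrm{II}(V_0,V_0)$. By \eqref{eq:coef}, $\bar a(D\sigma,D\sigma)$ is a positive multiple of
\[
|\nabla_{\mathsf W}\sigma|^2-\frac{2\,\mathrm{II}(V_0,V_0)^2}{(\gamma-1)\sigma^2},\qquad\text{where }|V_0|^2=1-\sigma^2 .
\]
We take $s$ so small that
\begin{equation}\label{eq:time}
\M_0>1\quad\text{and}\quad\bar a(D\sigma,D\sigma)<0\qquad\text{for }0<\sigma\le2s .
\end{equation}

\subsection{Existence}
We extend $b$ from $U_s$ to a function as in Case A. Choose a compact convex set $U'\subset O$ with $U_s$ in its interior. The supremum of the tangent planes of $b$ at points of $U'$ is convex and Lipschitz on $\R^d$, and it equals $b$ on $U'$. Mollify it at a small scale, and glue the result to $b$ with a cut-off that equals $1$ near $U_s$ and is supported inside $U'$. Since $\nabla^2b>0$ on $U'$, this gives a smooth convex Lipschitz function $b_1$ that equals $b$ near $U_s$.

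Let $\tilde b$ be the regularized maximum of $b_1$ and $K|y|-C$, first with $K$ large and then with $C$ large. It is smooth and convex, it equals $b$ near $U_s$, and it satisfies (A3). Each vector $\xi$ with $|\xi|^2\le\frac{\gamma-1}2$ is a value of $\nabla b$ at an interior point of $U_s$, where $\nabla^2b>0$. By convexity, $\nabla\tilde b$ takes this value nowhere else. So (A1) and (A2) hold.

Apply Theorem \ref{thm:A} to $\tilde b$, and restrict the solution to $U_s$. By \eqref{eq:trf} and backward invariance, $\Psi$ on $U_s$ does not depend on the extension. Over $U_s$ the shock is $O(\e)$-close to the wall in $C^2$, so it is strictly convex. The other properties follow from Theorem \ref{thm:A} and \eqref{eq:time}.

\subsection{Uniqueness}
Consider two $R$-layers over $U_s$. The proof of Lemma \ref{lem:tr} uses only backward orbits. So \eqref{eq:rigid} holds on $U_s$, and \eqref{eq:diff} holds for test functions supported there.

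Take $F,G$ for $\tilde b$ as in Section \ref{ss:uniq}. Let $\chi(\sigma)$ be smooth and nondecreasing, zero for $\sigma\le s$, positive for $\sigma>s$, and equal to $1$ for $\sigma\ge2s$. Use $v=\chi Y(Fw)$ in \eqref{eq:diff}. We repeat the derivation of \eqref{eq:id} with $\chi\omega$ in place of $\omega$. The previous terms reappear with the factor $\chi$. With $\zeta=-D\sigma$ and $\xi=Dw$, the new terms are
\begin{multline*}
\e\iint F\chi'\Big(\tfrac12(\beta\cdot\zeta')\,a(\xi,\xi)-a(\xi,\zeta)\,\beta\cdot\xi'+O(|\xi||w|)\Big)\dif m\dif z\\
+\frac12\int_{z=1}F\chi'G\,(\beta\cdot\zeta')\,w^2\dif m .
\end{multline*}
On $\{s\le\sigma\le2s\}$ we have $\zeta_0=0$, $\zeta_\parallel>0$ and $\alpha_3:=\alpha_2\sigma^2(\M_0^2-1)>0$. For $(\bar a,\bar\beta)$ the quadratic form in $\xi$ equals
\[
|\bar\beta|\Big(\tfrac12\zeta_\parallel\big(\alpha_1\xi_0^2+\alpha_2|\xi_\perp|^2+\alpha_3\xi_\parallel^2\big)-\alpha_2(\zeta_\perp\cdot\xi_\perp)\xi_\parallel\Big).
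\]
It is positive definite, because \eqref{eq:time} says that $\alpha_2|\zeta_\perp|^2<\alpha_3\zeta_\parallel^2$. It remains so for $(a,\beta)$ when $\e,\mu$ are small. The new boundary term is positive as well.

Inequality \eqref{eq:poin} holds for each $y$. So the $O$-terms and the term containing $\varrho$ are absorbed as before, now with the weight $\chi+\chi'$. We conclude that
\[
\e\iint\chi F|Dw|^2\dif m\dif z+\int_{z=1}\chi Fw^2\dif m\le0 .
\]
Hence $w=0$ over $U_s$. In particular the flow over the cap does not depend on the extension $\tilde b$. The proof of Theorem \ref{thm:B} is complete.\qed

\end{document}
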